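\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ms}{\mathscr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\head}[1]{\smallskip\noindent{\bf #1}}

\begin{document}

\title[Non-reversible Ising dynamics]{Phase Coexistence for Non-reversible Ising Dynamics in Every Dimension $d\ge 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zero-temperature Ising dynamics on $\Z^d$, $d\ge2$, keeps its two phases under every small perturbation which is attractive, of finite range, and symmetric under spin flip combined with space inversion. Detailed balance is not assumed. In particular, the majority-vote model has a phase transition in every dimension $d\ge2$. For $d\ge3$ there are also stationary states with a rigid interface. On the torus, both phases survive longer than any power of the volume.
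\end{abstract}

\maketitle

\section{Introduction}

A cold ferromagnet remembers the sign of its magnetization. Peierls \cite{Pe} proved this for the Ising model, and Dobrushin \cite{Do} showed that in dimension $d\ge3$ it also remembers the position of a flat interface. Both proofs are computations with the Gibbs measure.

The potential theoretic and martingale approaches to metastability \cite{BH,BL} also start from the stationary state. Landim, Marcondes and Seo \cite{LMS} characterized metastability by a resolvent equation in which this state does not appear. They proposed to attack in this way non-reversible dynamics whose stationary state is unknown, such as the superposition of Glauber and Kawasaki dynamics. For a spin system with fixed rates this program meets a basic obstacle: one first has to show that there are wells at all.

Grinstein, Jayaprakash and He \cite{GJH} predicted that spin systems with the symmetries of the Ising model behave like it, with or without detailed balance. The standard test case is the majority-vote model \cite{dO}. Each spin adopts the majority value of its neighbors, tosses a coin in case of a tie, and errs with a small probability. Simulations show an ordered phase, but we know of no proof in the literature for any lattice $\Z^d$.

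In this article we prove that the ordered phase exists for all $d\ge2$, for this model and for every small attractive symmetric perturbation of the zero-temperature dynamics. We also extend Dobrushin's theorem to this class. These results are stated in Theorem \ref{t1}. Theorem \ref{t2} gives the consequences for the dynamics on a torus.

\subsection*{Earlier work}

The known proofs of coexistence without detailed balance mostly rest on Toom's theorem \cite{To} and its extensions \cite{Gr2,SST,CL}. They require droplets to shrink at linear speed, and their conclusion survives a small bias in the noise. They cannot apply here, because our class contains the Ising model, which loses one phase under any bias.

In dimension one, attractive nearest-neighbor systems with positive rates are ergodic \cite{Gr1}. Noisy majority dynamics is non-ergodic on regular trees, by Bramson and Gray \cite{BG} and Ding and Huang \cite{DH}, and on some other non-amenable graphs \cite{DG}. Bricmont and Van Den Bosch \cite{BV} treat an interpolation between the planar model and its mean-field version. Phase ordering from biased initial states is known at zero temperature \cite{FSS} and for the reversible planar dynamics \cite{GS}.

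We now describe the argument.

\head{The difficulty.} By symmetry a flat interface has no velocity, so droplets shrink only by curvature. This effect tends to zero with the size of the droplet, while the perturbation is fixed. One has to show that the perturbation only changes the coefficient of the curvature.

\head{Renormalization of a line.} We show by induction on the scale that a diagonal interface follows the heat equation in mean, with an error much smaller than its fluctuations. At the next scale this error is averaged over a nearly Gaussian field. Its dependence on the slope cancels by symmetry, its linear dependence on the curvature corrects the diffusion constant, and the rest contracts.

Three microscopic facts are carried along in the induction. Overhangs disappear, nearby interfaces coalesce exactly, and information travels along the interface diffusively.

\head{Higher dimensions.} For $d\ge3$ a flat interface is pinned by the lattice, and no heat equation describes it. We apply the induction instead to a single step in a two-dimensional layer, the other layers being filled in lexicographic order. A half-space whose slopes have very different orders of magnitude looks everywhere like such a step. These half-spaces confine and erase droplets in the bulk, on flat interfaces, and on all the intermediate structures at once.

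\head{Borrowed ideas.} The relation between zero-temperature interfaces and the exclusion process is classical \cite{Sp,LST}. Droplets are eroded slice by slice in \cite{FSS}. Our treatment of sparse defects follows G\'acs \cite{Ga}. The renormalization of a diffusion constant, with the drift removed by symmetry, is in the spirit of Bricmont and Kupiainen \cite{BK}. The area between two ordered interfaces is used to prove coalescence in \cite{Wi,CLL}.

\head{What remains open.} We do not identify the time-scale of the tunneling between the two phases on the torus. We also do not treat non-attractive perturbations, fast stirring, or the variant of the majority rule in which a tie leaves the spin unchanged.

\section{Main Results}

Fix $d\ge2$ and $\varrho\ge1$, and let $\Omega=\{-1,1\}^{\Z^d}$. Denote by $\ms L_0$ the generator of the zero-temperature dynamics: at rate one each spin takes the majority value of its $2d$ neighbors, and a fair coin decides ties.

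A \emph{rule} is an increasing map $m:\Omega\to\Omega$ which reads and changes only the spins in $[-\varrho,\varrho]^d$. Write $m_v$ for its translate by $v$. For a probability measure $\pi$ on rules, let
\[
(\ms L_\epsilon f)(\sigma)=(\ms L_0f)(\sigma)+\epsilon\sum_{v\in\Z^d}\sum_m\pi(m)\,[f(m_v\sigma)-f(\sigma)]\;.
\]
Let $(\Theta\sigma)(v)=-\sigma(-v)$. We assume throughout that $\pi$ is invariant under $m\mapsto\Theta m\Theta$.

Write $v=(v_1,v_2,z)$ with $z=(z_3,\dots,z_d)\in\Z^{d-2}$, and call $\Z^2\times\{z\}$ the \emph{layer} $z$. A choice of signs $s_3,\dots,s_d$ orders the layers: $z\prec z'$ if $s_i(z_i'-z_i)>0$ at the largest index $i$ where they differ. A \emph{background} is a configuration equal to $+1$ on an initial segment of such an order and to $-1$ on the other layers. We identify it with this segment. The two constant configurations are backgrounds. For $d\ge3$, so is the half-space $\{z_d\le0\}$.

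\begin{theorem}\label{t1}
There is $\epsilon_0=\epsilon_0(d,\varrho)>0$ such that, for $\epsilon\le\epsilon_0$ and every background $b$, the generator $\ms L_\epsilon$ has a stationary state $\mu_b$ with
\[
\sup_{b,v}\mu_b[\sigma(v)\ne b(v)]\le\frac15\;,\qquad\lim_{\epsilon\to0}\,\sup_{b,v}\mu_b[\sigma(v)\ne b(v)]=0\;.
\]
In particular, the upper and lower stationary states are distinct for all $d\ge2$. For $d\ge3$ there are infinitely many stationary states which are not translation invariant.
\end{theorem}

\begin{remark}
Up to a change of the time unit, the class contains the following models.
\begin{itemize}
\item The majority-vote model. The two rules set the spin at the origin to $\pm1$.
\item Any mixture of heat-bath dynamics at several low temperatures, as in \cite{GLM}.
\item The low-temperature heat-bath dynamics superposed with stirring \cite{DFL} at a small fixed rate.
\end{itemize}
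\end{remark}

We use the graphical construction \cite{Li}. Poisson \emph{marks} attached to the sites define increasing random maps $\Phi_{s,t}:\Omega\to\Omega$. On the torus of side $N$, with generator $\ms L_{\epsilon,N}$, define the wells
\[
\mc E_N^\pm=\big\{\sigma:\P[\Phi_{0,N}\sigma\ne\Phi_{0,N}(\pm1)]\le1/N\big\}\;.
\]

\begin{theorem}\label{t2}
Let $\epsilon\le\epsilon_0$ and $k\ge2$. For $N$ large, with probability at least $1-N^{-k}$, the chain started from $+1$ has average spin at least $1/2$ at all integer times $t\le N^k$. Hence the mixing time is superpolynomial.

Moreover, the wells are disjoint. Let $N^2\le\theta_N\le N^k$ and $s>0$, and let $F_N$ solve
\[
(s-\theta_N\ms L_{\epsilon,N})F_N=g_+\mathbf 1_{\mc E_N^+}+g_-\mathbf 1_{\mc E_N^-}\;.
\]
Then $F_N\to g_\pm/s$ uniformly on $\mc E_N^\pm$.
\end{theorem}

Thus the resolvent condition of \cite{LMS} holds on all these time-scales, with two wells and vanishing jump rates.

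Section \ref{s3} formulates the induction and deduces both theorems from it. Sections \ref{s4}--\ref{s9} contain the inductive step. Section \ref{s10} treats the initial scales.

\section{Conditions on the Interface}\label{s3}

\subsection{Notation}

An \emph{orientation} is a choice of the signs $s_i$ and of a coordinate $y=\pm v_1\pm v_2$. Let $x$ be the other diagonal coordinate, so that $x+y$ is even, and let $|v|=\max(|x|,|y|,|z|_\infty)$. A site is \emph{over} a set $I$ if $x\in I$. All statements below are made for each of the finitely many orientations.

Let $b^+=\{z\preceq0\}$, $b^-=\{z\prec0\}$ and $\xi_t^\pm=\Phi_{0,t}b^\pm$. For $d=2$, $b^\pm$ are the constant configurations. For $g:\Z\to\R$, let $[g]$ be equal to $b^+$ where $y\le g(x)$ and to $b^-$ elsewhere. A \emph{solution} is a process $\sigma_t=\Phi_{0,t}\sigma_0$, and $\sigma^g$ is the solution started from $[g]$.

Fix
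\[
\delta=10^{-2},\quad\kappa=10^{-8},\quad\gamma=10^{-20},\quad\tau=10^{-4}\gamma,\quad\alpha=\tfrac12+\gamma\;.
\]
\emph{Scales} are powers of two, and times are integers unless stated otherwise. Fractional powers are rounded accordingly. Let $\mc H(c)$ be the set of $g$ with $|g(x)-g(x')|\le c|x-x'|^\alpha$ for all $x,x'$. By inf-convolution, a function which satisfies this bound up to an additive constant is within that constant of $\mc H(c)$. For a scale $\ell$, set
\begin{gather*}
\mc R_\ell=\mc H(\ell^{-\tau}),\quad w_\ell=\ell^{(1+\gamma)/2},\quad r_\ell=\ell^{1/20},\quad J_\ell=[-\ell^{1+\gamma},\ell^{1+\gamma}],\\
\Lambda_\ell=\{|v|\le\ell^3\},\qquad\omega_\ell(x)=\ell^{1/3}+\ell^{-\gamma/10}(|x|-\ell)_+^\alpha\;.
\end{gather*}

\begin{definition}
A solution lies \emph{between} $f^-$ and $f^+$ at time $t$ in a set $\Lambda$ if, on $\Lambda$,
\[
\xi^-_t\le\sigma_t\le\xi_t^+,\qquad\sigma_t=\xi_t^-\text{ where }y>f^+(x),\qquad\sigma_t=\xi_t^+\text{ where }y\le f^-(x)\;.
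\]
It is \emph{within $f$ of $g$} if it lies between $g-f$ and $g+f$. It is \emph{$\ell$-tame} if, in $\Lambda_\ell$, it is within $\ell^{1/10}$ of some $g\in2\mc R_\ell$ with $|g(0)|\le\ell^2$. Its \emph{top} at $x$ is the largest $y$ such that $\sigma_t\ne\xi^-_t$ at some site $(x,y,z)$ of the set considered.
\end{definition}

For $D\in[1/4,1]$ let $P_t=e^{tD\Delta}$, where $\Delta$ is the Laplacian on $\Z$, and let $p_t$ be its kernel. It preserves $\mc H(c)$. We use freely its Gaussian tails and the bounds
\[
\|\nabla^kp_t\|_\infty\le C(1+t)^{-(k+1)/2},\qquad\|\nabla^kP_tg\|_\infty\le Cc\,t^{(\alpha-k)/2}\quad(g\in\mc H(c),\ k\ge1)\;.
\]
Since $|1+u|^\alpha\le1+\alpha u-cu^2+Cu^4$, there is an absolute constant $K_0\ge10$ such that
\begin{equation}\label{conc}
\sum_xp_\theta(x)\,|s'+x|^\alpha\le s^\alpha\Big(1+\frac{|s'-s|}s-\frac{c\,\theta}{s^2}\Big)
\end{equation}
whenever $\theta\ge1$, $s\ge K_0\sqrt\theta$ and $|s'-s|\le\sqrt\theta$.

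We say that \emph{influence has speed $r$} at $(v,t)$ if the backward exploration of the marks from $(v,t)$ to time $t-1$ stays within distance $r$ of $v$. For large $r$ this fails with probability at most $e^{-r}$. When we call distant events independent, we mean the versions computed from the nearby marks. They coincide with the true events when influence has speed $r$.

Finally, recall Freedman's inequality \cite{Fr}. A martingale started at $0$, with jumps at most $b$ and predictable variance at most $V$, exceeds $u$ in absolute value with probability at most $2\exp\{-u^2/(2V+2bu)\}$.

\subsection{The conditions}

Let $Q$ be a large constant depending on $d$.

\head{Condition $\mf B_R$.} For all backgrounds $b$ and sites $v$,
\[
\P[\Phi_{-R-1,0}b(v)\ne\Phi_{-R,0}b(v)]\le R^{-Q^4}\;.
\]

The next six conditions involve two constants $D_\ell$ and $\chi_\ell$, and $P_t$ is taken with $D=D_\ell$. They are required for all $g\in\mc R_\ell$ with $|g(0)|\le1$. By translation they apply around any point of any interface.

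\head{Condition $\mf T_\ell$} (tails). With probability at least $1-\ell^{-Q^3}$, $\sigma^g$ is within $w_\ell$ of $P_tg$ over $\{0\}$ at all times $t\le\ell^2$.

\head{Condition $\mf S_\ell$} (shape). With probability at least $1-\ell^{-Q^2}$, $\sigma^g$ is $\ell$-tame at all times $t\le\ell^2$.

\head{Condition $\mf L_\ell$} (locality). Let $\sigma_0,\sigma_0'$ be any configurations which agree over $J_\ell$ in $\Lambda_\ell$. Evolve them with marks which coincide over an interval containing $J_\ell$, possibly $\Z$, and are independent elsewhere. The following event has probability at most $\ell^{-Q^2}$: for some $t\le\ell^2$, both solutions are $\ell$-tame at all times in $[r_\ell,t]$, and at time $t$ they differ over $[-\ell,\ell]$ in $\frac12\Lambda_\ell$.

\head{Condition $\mf C_\ell$} (coalescence). If $g\le g'\in\mc R_\ell$ and $[g]$, $[g']$ differ at one site, then $\P[\sigma^g_{\ell^2}\ne\sigma^{g'}_{\ell^2}]\le\ell^{-3/2+\kappa}$.

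\head{Condition $\mf Z_\ell$} (zipping). For any $\sigma_0$, the probability that (i) holds and (ii) fails is at most $\ell^{-Q}$.
\begin{itemize}
\item[(i)] At time $r_\ell$, $\sigma$ is within $\omega_\ell$ of $g$ in $\Lambda_\ell$.
\item[(ii)] At time $\ell^2$, over $[-2K_0\ell,2K_0\ell]$ in $\frac12\Lambda_\ell$, $\sigma$ is within $\ell^{1/10}$ of $P_{\ell^2}g+f$ for some $f\in\mc H(\ell^{-\gamma/100})$.
\end{itemize}

Define the \emph{height} $h^g_\ell(x)$ as the top of $\sigma^g$ at time $\ell^2$, truncated to the interval $P_{\ell^2}g(x)+[-w_\ell,w_\ell]$. It is increasing in $g$. For even $k$, $h_\ell^{g+k}$ has the law of $h_\ell^g+k$. Let $V_\ell(g)=\sum_{x\in2J_\ell}\Cov(h_\ell^g(0),h_\ell^g(x))$.

\head{Condition $\mf M_\ell$} (moments).
\[
|\E h^g_\ell(0)-P_{\ell^2}g(0)|\le\ell^{1/2-\delta}\;,\qquad|V_\ell(g)-\chi_\ell\,\ell^2|\le\ell^{2-\delta/2}\;.
\]

\begin{theorem}\label{t3}
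There are $Q$, $L_0$ and $\epsilon_0>0$ such that, for $\epsilon\le\epsilon_0$, the six conditions hold at all scales $\ell\ge L_0$, and $\mf B_R$ holds for all $R\ge1$. Moreover, the probability in $\mf B_R$ decays faster than any power of $R$.
\end{theorem}

\begin{proof}
By Section \ref{s10}, for $\epsilon=0$ the six conditions hold at all scales $\ell\ge L_0$, with $D_\ell=1/2$, $\chi_\ell=1$ and a factor $2$ to spare. Also, backgrounds do not move.

Fix a large $L_1$. Up to an arbitrarily small probability, uniformly in the data, a condition at a scale below $L_1$ involves only the marks in a bounded region. For small $\epsilon$ this region is unlikely to contain a mark of the perturbation. Hence we may choose $\epsilon_0$ so that the six conditions hold on $[L_0,L_1]$, $\mf B_R$ holds for $R\le L_1$, and $\P[\Phi_{0,t}b(v)\ne b(v)]\le1/10$ for $t\le L_1$.

Let $n_0=1$ and $n_{k+1}=\lceil(1+\kappa)n_k\rceil$. For a scale $L>L_1$ with $2^{n_k}\le L<2^{n_{k+1}}$, set
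\begin{equation}\label{base}
\ell=2^{n_{k-1}},\qquad K=L/\ell\in[\ell^\kappa,\ell^{3\kappa}]\;.
\end{equation}
Assume the conditions on $[L_0,L)$. Section \ref{s4} proves $\mf B_R$ for $R\le L$, and the last assertion of the theorem. Sections \ref{s6}--\ref{s9} prove $\mf S_L$, $\mf L_L$, $\mf T_L$, $\mf M_L$, $\mf C_L$ and $\mf Z_L$, in this order, with $|D_L-D_\ell|+|\chi_L-\chi_\ell|\le2\ell^{-\delta/2}$. These proofs only require $L_1$ to be large. Summing the increments, we have throughout the induction
\begin{equation}\label{const}
|D_{\ell'}-D_{\ell''}|+|\chi_{\ell'}-\chi_{\ell''}|\le(\ell'\vee L_1)^{-\delta/3}\qquad\text{for }\ell'\le\ell''\;.
\end{equation}
In particular the constants stay close to $1/2$ and $1$.
\end{proof}

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}

By $\mf B$, $\Phi_{-R,0}b$ converges almost surely. The law $\nu_b$ of the limit is invariant at integer times. Averaging its evolution over real times in $[0,1]$ gives a stationary state $\mu_b$. For every $R_1$,
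\begin{equation}\label{close}
\sup_{R\ge R_1}\P[\Phi_{-R,0}b(v)\ne b(v)]\le\P[\Phi_{-R_1,0}b(v)\ne b(v)]+\sum_{R\ge R_1}R^{-Q^4}\;.
\end{equation}
Let $\epsilon\to0$ and then $R_1\to\infty$. This proves the limit in Theorem \ref{t1} for $\nu_b$. It follows for $\mu_b$, since $b$ does not move under $\ms L_0$. Decreasing $\epsilon_0$ gives the bound $1/5$. For $d\ge3$, the half-spaces $\{z_d\le j\}$ yield distinct states. This proves Theorem \ref{t1}.

On the torus let $r=N^{1/3}$. The following holds up to time $2N^{k+1}$, except with probability smaller than any power of $N$. Influence has speed $r$ and, by Theorem \ref{t3}, $\Phi_{t-r-1,t}(+1)=\Phi_{t-r,t}(+1)$ for all $t$. Then $\Phi_{t',t}(+1)=\Phi_{t-r,t}(+1)$ for all $0\le t'\le t-r$. This field has range of dependence $2r^2$ and, by \eqref{close}, mean at least $3/5$. The same is true of $\Phi_{0,t}(+1)$ for $t\le r$. Hoeffding's inequality on sublattices gives the first assertion of Theorem \ref{t2}. By symmetry, the wells are disjoint.

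By the same identity and monotonicity, $\P[\Phi_{0,t+N}(+1)\ne\Phi_{t,t+N}(+1)]\le N^{-2}$ for real $t\le N^{k+1}$. Markov's inequality gives $\P[\Phi_{0,t}(+1)\notin\mc E_N^+]\le1/N$. Thus a chain started in $\mc E_N^+$ is in $\mc E^+_N$ at any given time of $[N,N^{k+1}]$ with probability at least $1-2/N$. Insert this in the representation of $F_N$ as a Laplace transform in time. \qed

\section{Condition $\mf B$: erosion of droplets}\label{s4}

Let $R>L_1$. In this section only,
\[
\ell=R^{1/3},\quad r=\ell^{\gamma/(100d)},\quad w=w_\ell,\quad\rho_0=\ell^{1/2+3\gamma/4},\quad q_i=10\,r^{4(i-3)}w\;,
\]
with $q_i$ rounded to an even integer. We derive $\mf B_R$ from $\mf B_r$ and $\mf T_\ell$. Balls refer to the norm $\|v\|=|v_1|+|v_2|+\sum_{i\ge3}q_i|z_i|$. Note that $|v|\le r^4$ implies $\|v\|=o(\rho_0)$.

By translation it is enough to consider the spin at the origin. We work in the box $|v|\le2R^2$, $-R-1\le t\le0$, and assume that influence has speed $r$ there. A process which coincides with some solution on each set $\{|v'-v|\le r\}\times\{t,t+1\}$ is then itself a solution. We call this \emph{gluing}.

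Call $(v,t)$ \emph{bad} if $\Phi_{t-r-1,t}b(v)\ne\Phi_{t-r,t}b(v)$ for some background $b$. Only $r^{Cd}$ backgrounds can be distinguished near $v$. Hence, by $\mf B_r$, a point is bad with probability at most $r^{Cd-Q^4}$.

For integers $\rho\le\ell$ let $g_\rho(x)=3\rho-\ell^{-\tau}|x|^\alpha$. An \emph{attempt} started at time $s$ \emph{fails} at the first $t\in(s,s+\ell^2]$ at which one of the following occurs in the box:
\begin{itemize}
\item there is a bad point;
\item the bound of $\mf T_\ell$ is violated by a solution started at time $s$ from a translate of some $[g_\rho]$, in some orientation.
\end{itemize}
Only polynomially many translates are needed. For large $Q$, an attempt fails with probability at most $1/R$.

\begin{lemma}\label{heal}
Let $b$ be a background and $E$ a union of $N$ balls of radius $A\rho_0$, centered in $\{|v|\le R^2\}$. At the start of an attempt, start one solution from $b$, and another from $b$ with the spins in $E$ set to $+1$. Until the attempt fails, they differ only within distance $C(A,N,d)\rho_0$ of $E$. If it does not fail, they coincide at its end. The same holds with $-1$ in place of $+1$.
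\end{lemma}

\begin{proof}
Let the attempt start at time $0$. We treat $+1$; the other case is symmetric. Until the attempt fails there are no bad points. Hence $\Phi_{0,t}b'(v)=\Phi_{(t-r)\vee0,t}b'(v)$ for every background $b'$. This value depends only on the restriction of $b'$ to the layers within distance $r^2$ of $v$, which we call \emph{near} $v$.

\emph{Step 1: reduction to one ball.} We may assume that $b$ is constant or equal to $\{z\preceq0\}$, with all signs $s_i$ positive. Let
\[
A_j=\{z:(z_j,\dots,z_d)\preceq0\}\quad(3\le j\le d),\qquad A_{d+1}=\varnothing\;.
\]
Cover $E$ by balls of radius $2\rho$, and call the concentric balls of radius $20\rho$ large. If two large balls meet, discard one center. If $j$ is the largest index for which a center has $z_j\ne0$, and its large ball meets $\{z_j=0\}$, move this center to $\{z_j=0\}$. After each operation multiply $\rho$ by $100$.

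After at most $Nd$ operations the large balls are disjoint. In each of them, seen from the center or from an adjacent layer, $b$ agrees with $+1$ or with some $A_k$. The first case is trivial. By gluing, it is enough to take $b=A_k$ and $E=\{\|v\|\le2\rho\}$, and to show that the difference stays in $\{\|v\|\le4\rho\}$ and vanishes at time $\ell^2$.

\emph{Step 2: barriers.} Fix $j\ge k$ and an orientation with $s_i=1$ for $i\ge j$. Then $A_j\supset A_k$ is an initial segment. Let
\[
\Gamma_z(x,t)=P_tg_\rho(x)-\sum_is_iq_iz_i\quad(z\notin A_j),\qquad\Gamma_z=+\infty\quad(z\in A_j)\;.
\]
The \emph{barrier} is the solution which starts with $+1$ exactly where $y\le\Gamma_z(x,0)$. It dominates both of our solutions. If $z\prec z'$ are within distance $4r^2$, then $\Gamma_z\ge\Gamma_{z'}+5w$.

For $z\notin A_j$, let $\sigma^z$ start from $+1$ on the layers before $z$, from $-1$ on the layers after $z$, and like the barrier on layer $z$. This is a translate of $[g_\rho]$. Where $|y-\Gamma_z(x,t)|>w$, $\sigma^z$ therefore equals the solution started from $\{z'\preceq z\}$ or $\{z'\prec z\}$, according to the side.

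Call $z$ \emph{active} at $(v,t)$ if it is near $v$ and $|y-\Gamma_z(x,t)|\le w$. At most one layer is active. If $z$ is active, set $\tilde\sigma_t(v)=\sigma^z_t(v)$. If none is, set $\tilde\sigma_t(v)=\Phi_{0,t}b'(v)$, where $b'$ is a background which agrees near $v$ with $\{z:y\le\Gamma_z(x,t)\}$.

Consider the set $\{|v'-v|\le r\}\times\{t,t+1\}$. If some layer $z$ within distance $2r^2$ of $v$ has $|y-\Gamma_z(x,t)|\le2w$, then $\tilde\sigma=\sigma^z$ on this set, by the two preceding paragraphs. Otherwise a single background $b'$ serves on the whole set. By gluing, $\tilde\sigma$ is the barrier.

\emph{Step 3: choice of a barrier.} Fix $(v,t)$. For $k\le d$, the complement of $A_k$ is the union of the sets
\[
S_j=\{z:z_j\ge1,\ z_i=0\text{ for }i>j\},\qquad k\le j\le d\;.
\]
If none of them contains a layer near $v$, then $\Phi_{0,t}A_k(v)=\Phi_{0,t}(+1)(v)$ and there is nothing to prove. Otherwise take the smallest $j$ for which $S_j$ does. Then $A_j=A_k$ near $v$. For $k=d+1$ take $j=d+1$.

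Choose the coordinate $y$ and the signs $s_i$, $i<j$, so as to maximize $y+\sum s_iq_iz_i$ at $v$. Since $z_j\ge-r^2$ and $|z_i|\le r^2$ for $i>j$, the maximum is $\|v\|-o(\rho)$. By Step 2, this barrier equals $\Phi_{0,t}A_k$ at $v$ as soon as $\|v\|>\sup P_tg_\rho+\rho/2$. Finally, $P_tg_\rho\le3\rho$ for all $t$, and $P_{\ell^2}g_\rho\le3\rho-c\ell^{\alpha-\tau}\le-\rho$.
\end{proof}

\begin{proof}[Proof of $\mf B_R$]
Fix an integer $N$. Bad points at distance greater than $r^3$ are independent. So, except with probability $R^{-N}$, all bad points of the box lie in $N$ clusters of diameter at most $2r^3$.

Let $\xi_t=\Phi_{t-r,t}b$. This process obeys the dynamics except at bad points. At time $-R+r$, the solutions started from $b$ at times $-R$ and $-R-1$ agree with it outside the bad points. Start an attempt then. After a failure at time $t$, start a new attempt at time $t+r$. It uses only marks after time $t$. Hence, except with probability $R^{-N}$, one of the first $N$ attempts succeeds, and it ends before time $0$.

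We claim that at the start of each of these attempts, in the backward cone of the origin, both solutions differ from $\xi$ only in $N$ balls of radius $O(\rho_0)$, one for each cluster. Suppose that this holds at the start $s$ of an attempt, and let $E$ be the union of the doubled balls. If the attempt lasts until $s+r$, both solutions then lie between the $+1$ and $-1$ solutions of Lemma \ref{heal}. Indeed, within distance $r^2$ of the original balls the latter equal $\Phi_{s,s+r}(\pm1)$, and elsewhere our solutions equal $\xi_{s+r}=\Phi_{s,s+r}b$.

The lemma confines the difference until the failure. From then to the next start, the difference spreads by $O(r^2)$ and is created only at bad points. This proves the claim.

At the end of the successful attempt both solutions equal $\xi$ in the cone, so they agree at the origin at time $0$. As $N$ is arbitrary, we obtain $\mf B_R$, and any other power for large $R$.
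\end{proof}

\section{Comparison estimates}\label{s5}

In Sections \ref{s5}--\ref{s9}, $L$ is the new scale and $\ell$, $K$ are given by \eqref{base}. We write $D=D_\ell$, $\chi=\chi_\ell$ and
\[
\lambda=L^{1/40},\qquad r=L^{1/4000},\qquad w(T)=(T\vee\lambda^2)^{(1+\gamma)/4}\;.
\]
Let $\mc G$ be the event that the following hold for $|v|\le L^4$ and $|t|\le L^3$.
\begin{itemize}
\item Influence has speed $r$.
\item $\Phi_{t-r-1,t}b(v)=\Phi_{t-r,t}b(v)$ for all backgrounds $b$.
\item For $t\ge0$, every segment of length $r^3$ in the direction $y$ of layer $0$ contains a site where $\xi_t^+\ne\xi_t^-$.
\end{itemize}
By the first two items, $\Phi_{s,t}b^\pm=\xi_t^\pm$ for $0\le s\le t-r$, and these fields have range of dependence $2r^2$. By \eqref{close}, $\xi^+_t\ne\xi_t^-$ with probability at least $3/5$ at each site of layer $0$. Together with $\mf B_r$, this gives $\P[\mc G^c]\le L^{-2Q^3}$. By the third item, if $\sigma$ lies between $f^-$ and $f^+$, its top lies in $[f^--r^3,f^+]$.

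\emph{All pathwise assertions below are made on $\mc G$.} The other exceptional events concern the marks after a stopping time, so that the conditions bound their conditional probabilities. A box in which a solution is controlled shrinks at speed $L^{1/2}$. This is immaterial for boxes of size $L^3$, and we do not record it.

\begin{lemma}\label{restart}
Fix $A\ge1$. Assume that $\sigma$ lies between $f^-,f^+\in A\mc R_L$ at time $s$.
\begin{itemize}
\item[(a)] For $t\ge s+r$, $\ \Phi_{s,t}[f^--4r^2]\le\sigma_t\le\Phi_{s,t}[f^++4r^2]$.
\item[(b)] Except with probability $L^{-3Q^2}$, for all $T\le L^2$, at time $s+T$ the solution lies between $P_Tf^--Cw(T)$ and $P_Tf^++Cw(T)$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to check (a) at time $s+r$. Where $y>f^++2r^2$, we have $\sigma_{s+r}=\xi^-_{s+r}=\Phi_{s,s+r}b^-$. Elsewhere $\Phi_{s,s+r}[f^++4r^2]=\Phi_{s,s+r}b^+=\xi^+_{s+r}$. The upper bound follows in both cases, and the lower bound is symmetric.

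For (b), note that $A\mc R_L\subset\mc R_{\ell'}$ if $\ell'\le L/C$. Apply (a) and $\mf T_{\ell'}$ a bounded number of times, with $\ell'$ of order $\sqrt T\vee\lambda$. By \eqref{const}, replacing $D_{\ell'}$ by $D$ costs $o(w_{\ell'})$.
\end{proof}

\begin{lemma}\label{local}
Let $L^{1/2}\le\ell'<L$ and $g,g'\in\mc R_{\ell'}$.
\begin{itemize}
\item[(a)] Suppose that $[g]=[g']$ and the marks coincide over $x+J_{\ell'}$. Except with probability $L^{-2Q}$, the two solutions agree over $\{x\}$ up to time $\ell'^2$, and their heights at $x$ agree.
\item[(b)] If $|x-x'|>2\ell'^{1+\gamma}$, or if $g'(x')-g(x')\ge\ell'^{1/2+3\gamma}$, then
\[
|\Cov(h^g_{\ell'}(x),h^{g'}_{\ell'}(x'))|\le L^{-Q}\;.
\]
\item[(c)] If $g\le g'$ belong to $\frac12\mc R_{\ell'}$, then, for every interval $I$,
\[
\P[\sigma^g_{\ell'^2}\ne\sigma^{g'}_{\ell'^2}\text{ over }I]\le\ell'^{-3/2+\kappa}\sum_{x\in I+J_{\ell'}}(g'(x)-g(x)+2)\;.
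\]
\end{itemize}
Assertion {\rm(a)} extends to $\ell'=L$ once $\mf S_L$, $\mf L_L$ and $\mf T_L$ are proved.
\end{lemma}

\begin{proof}
Assertion (a) combines $\mf S$, $\mf L$ and $\mf T$. It gives the first case of (b), by resampling the distant marks.

In the second case, (a) allows us to replace $g'$ by $g'\vee(g+\ell'^{1/2+2\gamma})$. Resample the marks outside the tube $|y-g(x)|\le\ell'^{1/2+2\gamma}/3$. By $\mf T$, the old and the new solution equal their backgrounds outside a much thinner tube. These backgrounds agree in the inner half of the tube. By induction on time the two solutions agree there, so the height is unchanged. The tubes of $g$ and $g'$ are disjoint, and (b) follows.

For (c), interpolate linearly from $g$ to $g'$. Between two changes of the configuration over $I+J_{\ell'}$, use (a). At a change, add the new sites one at a time by arbitrarily small modifications of the profile, and use $\mf C$. At most $\sum(1+(g'-g)/2)$ sites are added.
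\end{proof}

\section{Condition $\mf S$: removal of overhangs}\label{s6}

The thickness of an interface is a subsolution of the heat equation, up to noise. Condition $\mf Z_\lambda$ provides an absorbing boundary for it. Let
\[
\vartheta=10K_0/L,\qquad\eta=3\lambda^{-\gamma/100},\qquad d_Y(x)=(\dist(x,Y)-2\lambda)_+\;.
\]
Note that $\eta=o(L^{-\tau})$. We say that $Y$ is \emph{$m$-dense} in $I$ if each point of $I$ is within distance $m$ of $Y$.

\begin{proposition}\label{wall}
Let $L^3/2\le R\le8L^3$, and let $I\subset[-R/2,R/2]$ be an interval of length at least $L^{1/2}$. Let $Y\subset I$ be $m$-dense in $I$, with $m\le\lambda^5$. Let
\[
g\in2\mc R_L,\quad|g(0)|\le L,\qquad a\in[\lambda^{1/5},\lambda^{1/4}],\qquad\beta\in[\lambda^{-\gamma/3},\lambda^{-\gamma/5}]\;.
\]
Assume that at time $t_0$, in $\{|v|\le R\}$, $\sigma$ is within $a+\beta d_Y^\alpha$ of $g$. Except with probability $L^{-2Q^2}$, the following holds for all multiples $t\le L^2$ of $\lambda^2$. At time $t_0+t$, $\sigma$ is within $2a+C\beta d_{Y_t}^\alpha$ of $P_tg+f_t$, where $f_t\in\mc H(\eta)$ and $Y_t$ is $C(m+\lambda^4)$-dense in $I+[-\vartheta t,\vartheta t]$.
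\end{proposition}

\begin{proof}
Count time from $t_0$. All times below are multiples of $\lambda^2$.

\emph{Step 1: envelopes.} Let
\begin{align*}
\overline f_t(x)&=\max\{y'-P_tg(x')-\eta|x-x'|^\alpha:\sigma_t\ne\xi^-_t\text{ at }(x',y',z')\},\\
\underline f_t(x)&=\min\{y'-1-P_tg(x')+\eta|x-x'|^\alpha:\sigma_t\ne\xi^+_t\text{ at }(x',y',z')\},
\end{align*}
where the sites range over the box. Both functions are in $\mc H(\eta)$, and $\sigma$ lies between $P_tg+\underline f_t$ and $P_tg+\overline f_t$. Let $u_t=\overline f_t-\underline f_t$. Over the box, $u_t\ge-r^3$. By Lemma \ref{restart}(b) we may assume that, for all $T\le t$,
\begin{equation}\label{sub}
\overline f_t\le P_T\overline f_{t-T}+Cw(T),\qquad\underline f_t\ge P_T\underline f_{t-T}-Cw(T)\;.
\end{equation}

\emph{Step 2: the sets $Y_t$.} Apply $\mf Z_\lambda$ during $[t-\lambda^2,t]$ to the profile $P_{t-\lambda^2}g+\underline f_{t-\lambda^2}$, around each integer $x_0$ in $[-3R/4,3R/4]$. Call $(x_0,t)$ a \emph{failure} if (i) holds and (ii) does not. Given the past, failures in one step at distance greater than $\lambda^4$ are independent. Hence, except with probability $(L^6\lambda^{-Q})^N$, all failures are covered by $N$ intervals of length $2\lambda^4$, each in a single step. Take $N=3Q^2$.

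Let $Y_0=Y$. Obtain $Y_t$ from $Y_{t-\lambda^2}+[-\vartheta\lambda^2,\vartheta\lambda^2]$ by deleting the points within distance $1$ of a failure of that step. Deleting one interval turns an $m'$-dense set into a $C(m'+\lambda^4)$-dense one, so $Y_t$ is as dense as claimed. Write $d_t=d_{Y_t}$. Every zero of $d_t$ is within distance $\vartheta T$ of a zero of $d_{t-T}$.

We prove by induction on $t$ that, for a large constant $C_1$,
\begin{equation}\label{bar}
u_t\le2a+C_1\,\beta\,e^{C_1\vartheta^2t}\,d_t^\alpha\;.
\end{equation}
Since $\vartheta^2t$ is bounded, this gives the proposition with $f_t=\underline f_t$.

\emph{Step 3: points with $s=d_t(x)>K_0\lambda$.} Choose a time $\theta\in[\theta_0/2,\theta_0]$, where $\theta_0=\min(s/K_0,1/\vartheta)^2$. Note that $w(\theta)=o(\beta s^\alpha)$. If $\theta>t$, use \eqref{sub} with $T=t$. As $u_0\le2a+2\beta d_0^\alpha+1$, this gives $u_t(x)\le2a+C\beta s^\alpha$.

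Otherwise, $d_{t-\theta}\le|\cdot-x^*|$ for a point $x^*$ with $\big||x-x^*|-s\big|\le\vartheta\theta\le\sqrt\theta$. By \eqref{conc} and Young's inequality, for $C_1$ large,
\[
e^{-C_1\vartheta^2\theta}P_\theta d^\alpha_{t-\theta}(x)\le s^\alpha\exp\{-c\,\theta(s^{-2}+\vartheta^2)\}\le(1-c')s^\alpha\;.
\]
The gain absorbs the noise in \eqref{sub} with $T=\theta$, and \eqref{bar} holds at $x$.

\emph{Step 4: a margin at points with $d_t(x)\le K_0\lambda$.} We claim that, for $t'\in\{t-\lambda^2,t\}$, all $x'$, and $s=|x-x'|+\lambda$,
\begin{equation}\label{margin}
\max\big\{\overline f_{t'}(x')-\underline f_{t'}(x),\ \overline f_{t'}(x)-\underline f_{t'}(x')\big\}\le o(\eta)\,s^\alpha\;.
\end{equation}
Let $k=\lambda^{\gamma/100}$ and $T\approx(ks)^2$. If $T\le t'$, use \eqref{sub}, the gradient bound for $P_T$ on $\mc H(\eta)$, and \eqref{bar} at time $t'-T$. As $d_{t'-T}(x)\le C\sqrt T$, the left-hand side of \eqref{margin} is at most
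\[
C\eta\,sT^{(\alpha-1)/2}+2a+C\beta T^{\alpha/2}+Cw(T)=o(\eta)\,s^\alpha\;.
\]
If $T>t'$, use \eqref{sub} from time $0$. The same bound holds without its first term.

\emph{Step 5: conclusion at these points.} Let $x_0$ be an integer nearest to a point of $Y_t$ within distance $(K_0+3)\lambda$ of $x$. Then $(x_0,t)$ is not a failure, and $d_{t-\lambda^2}\le(|\cdot-x_0|-\lambda)_+$. By \eqref{bar} at time $t-\lambda^2$ and the bound on the speed of influence, premise (i) holds. Therefore, over the zone $|x'-x_0|\le2K_0\lambda$, $\sigma_t$ is within $\lambda^{1/10}$ of $P_tg+F$, where
\[
F=P_{\lambda^2}\underline f_{t-\lambda^2}+f,\qquad f\in\mc H(\eta/2)\;.
\]
Here $f$ includes the effect of replacing $D_\lambda$ by $D$, which lies in $\mc H(C\lambda^{-\delta/3})$.

By \eqref{margin}, the first term of $F$ has gradient $o(\eta)\lambda^{\alpha-1}$ on the zone, so $F\in\mc H(\eta)$ there. In the maximum which defines $\overline f_t(x)$, sites over the zone thus contribute at most $F(x)+\lambda^{1/10}$. By \eqref{margin}, the other sites contribute at most $\underline f_t(x)$. The symmetric statement holds for $\underline f_t(x)$. Hence $u_t(x)\le2\lambda^{1/10}+1\le2a$.
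\end{proof}

To prove $\mf S_L$, apply the proposition to $\sigma^g$ with $t_0=0$, $R=8L^3$ and $Y=I=[-4L^3,4L^3]$. Over $I$ the thickness is at most $\lambda^3=o(L^{1/10})$, and $P_tg+f_t\in2\mc R_L$. Lemma \ref{restart}(b) covers the times which are not multiples of $\lambda^2$.

\section{Condition $\mf L$: propagation of discrepancies}\label{s7}

We first check that a tame solution is also tame at the lower scale. Let $\ell'=L^{1/3}$, and suppose that $\sigma$ is $L$-tame with profile $g$ at time $t-\ell'^2$. Since $L^{1/10}=o(\ell'^{1/3})$, we may apply $\mf Z_{\ell'}$ around every point. Let $F$ be the top at time $t$ minus the heat evolution of $g$. Except with probability $L^{-10}$,
\[
|F(x)-F(x')|\le\ell'^{-\gamma/100}|x-x'|^\alpha+3\ell'^{1/10}\;.
\]
This follows from $\mf Z_{\ell'}$ if $|x-x'|\le\ell'$, and from Lemma \ref{restart}(b) otherwise. So, at time $t$, $\sigma$ is $\ell$-tame around every point of its interface over $2J_L$.

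Let now $\sigma,\sigma'$ be as in $\mf L_L$. Stop them when one of them ceases to be tame after time $r_L$, or when a requirement of $\mc G$ fails for either set of marks. Away from the interface both equal the backgrounds, which are the same over $J_L$ except near its ends. So only the sites close to the interface have to be compared.

\head{Claim.} Suppose that they agree over an interval $J\subset J_L$ at a stopping time $s\ge r_L$. With conditional probability at least $1/2$, until they are stopped or until time $L^2$, they agree at distance more than $3L^{1+\gamma/2}$ from $J^c$.

\smallskip
Until time $s_0=s+\ell'^2$, discrepancies move by less than $L$. Let $g_n,g_n'$ be the tame profiles at time $s_0+n\ell^2$. Let $u_n=|g_n-g_n'|$, and $u_n=0$ after stopping. By Lemma \ref{restart}(a), at the next step both solutions lie between those started from
\[
g_n\wedge g_n'-2L^{1/10}\quad\text{and}\quad g_n\vee g_n'+2L^{1/10}\;.
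\]
By Lemma \ref{local}(a), the choice of marks does not matter at distance $L$ inside $J$. There $\mf M_\ell$ gives
\[
\E u_{n+1}\le P_{\ell^2}\E u_n+3\ell^{1/2-\delta}\;.
\]
Moreover, $u_0\le CL^{1/10}$ there, and $u_n(x)\le C(L^2+|x|)$ everywhere. By the Gaussian tail, $\E u_n\le CK^2\ell^{1/2-\delta}$ at distance $L^{1+\gamma/2}$ inside $J$.

Apply Lemma \ref{local}(c) at each of the $K^2$ steps. The solutions agree at distance $2L^{1+\gamma/2}$ inside $J$ at all times $s_0+n\ell^2$, except with probability
\[
CK^2\cdot\ell^{-3/2+\kappa}\cdot L^{1+\gamma}\cdot K^2\ell^{1/2-\delta}=o(1)\;.
\]
Between these times, $\mf L_\ell$ applies by the first paragraph, and discrepancies move by less than $L$. This proves the claim.

Until time $r_L$, discrepancies move by less than $L$. To reach $[-L,L]$, they must then cross at least $L^{\gamma/2}/10$ successive bands of width $4L^{1+\gamma/2}$. At the time of a crossing they overshoot by at most $r$. By the claim and the strong Markov property, the probability in $\mf L_L$ is at most $2^{-L^{\gamma/2}/10}+2\P[\mc G^c]$.

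\section{Conditions $\mf T$ and $\mf M$: renormalization}\label{s8}

In this section, and in the proof of $\mf C_L$, we neglect events of probability $L^{-Q/2}$ whenever the desired bound is a fixed power of $L$. All variables involved are polynomially bounded.

\subsection{A martingale decomposition}

Let $g\in\mc R_L$ and $\ell_*=\ell^{1-1000\kappa}$, and fix a step $\ell'\in\{\ell,\ell_*\}$. Let $g_0=g$, and let $g_n\in2\mc R_L$ be a tame profile of $\sigma^g$ at time $n\ell'^2$. Denote by $\E_n$ the conditional expectation at that time. Let $h_{n+1}$ be the height, at scale $\ell'$, of the solution started at that time from $[g_n]$. Set
\[
\zeta_{n+1}=h_{n+1}-\E_nh_{n+1},\qquad e_{n+1}=(\E_nh_{n+1}-P_{\ell'^2}g_n)+(g_{n+1}-h_{n+1})\;.
\]
Then $|\zeta_n|\le2w_{\ell'}$ and
\begin{equation}\label{dec}
g_n=P_{n\ell'^2}g+\sum_{j=1}^nP_{(n-j)\ell'^2}(\zeta_j+e_j)\;.
\end{equation}
We use this only at points $|x|\le L^{3/2}$, so that points beyond $L^2$ contribute negligibly.

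Let $k$ be an even integer close to $2L^{1/10}$, and let $h^\pm$ be the heights obtained from $g_n\pm k$. By Lemma \ref{restart}(a) and translation invariance,
\begin{equation}\label{err}
|g_{n+1}-h_{n+1}|\le\bar e_{n+1}:=h^+-h^-+2k\le Cw_{\ell'},\qquad\E_n\bar e_{n+1}=4k\;.
\end{equation}
With $\mf M_{\ell'}$ and \eqref{const}, this gives
\begin{equation}\label{err2}
(\E_ne_{n+1}^2)^{1/2}\le\ell^{1/2-\delta/4},\qquad\text{and}\quad(\E_ne_{n+1}^2)^{1/2}\le2\ell^{1/2-\delta}\ \text{ if }\ell'=\ell\;.
\end{equation}
Let $V_n(x)$ be $V_{\ell'}$ evaluated at $g_n$ seen from $x$. Then $|V_n-\chi\ell'^2|\le2\ell'^{2-\delta/3}$. By Lemma \ref{local}(b), up to a negligible term,
\begin{equation}\label{cov}
\Big|\E_n\langle\phi,\zeta_{n+1}\rangle\langle\psi,\zeta_{n+1}\rangle-\sum_x\phi(x)\psi(x)V_n(x)\Big|\le C\,\|\phi\|_1\|\nabla\psi\|_\infty\,\ell'^{3+3\gamma}\;.
\end{equation}
Consequently, the martingale part of \eqref{dec} at any point has predictable variance at most
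\begin{equation}\label{var}
Cw_{\ell'}^2+C\sum_{j\le(L/\ell')^2}\big(\ell'j^{-1/2}+\ell'^{1+3\gamma}j^{-1}\big)\le CL\;.
\end{equation}

\subsection{Proof of $\mf T_L$}

Take $\ell'=\ell$. The drift in \eqref{dec} is at most $CK^2\ell^{1/2-\delta}=o(\sqrt L)$. Apply Freedman's inequality to the terms $\zeta_j$, using \eqref{var}, and to the centered terms $\bar e_j$, using \eqref{err}. Use Lemma \ref{restart}(b) at intermediate times. With probability at least $1-1/L$, $\sigma^g$ stays within $w'=\sqrt L\log^3L$ of $P_tg$ in $\Lambda_L$ until time $L^2$.

At the first violation the solution is still within $2w'$. Restart from $P_tg\pm3w'$ by Lemma \ref{restart}(a), and repeat. A deviation $w_L/2$ in either direction requires more than $2Q^3$ successive violations. Each has conditional probability at most $1/L$. Sites outside $\frac12\Lambda_L$ are not influenced by the interface, except with exponentially small probability. This proves $\mf T_L$, with room to replace $D$ by the constant $D_L$ defined below.

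\subsection{Local equilibrium}

For $g\in\mc R_\ell$ let
\[
F_1(g)=\frac{\E h^g_\ell(0)-P_{\ell^2}g(0)}{\ell^{1/2-\delta}},\qquad F_2(g)=\frac{V_\ell(g)-\chi\ell^2}{\ell^{2-\delta/2}}\;.
\]
By $\mf M_\ell$, $|F_i|\le1$. Let $W=8J_\ell$ and $\check f(x)=-f(-x)$.

\begin{lemma}\label{G}
There are functions $G_1,G_2$ of the increments of a profile on $W$, bounded by $1$, such that the following hold up to errors $O(\ell^{-1/10})$.
\begin{itemize}
\item[(a)] With step $\ell$, $\ \E F_i(g_{n+1}(x+\cdot))=\E G_i(g_n(x+\cdot))$.
\item[(b)] $|G_i(f)-G_i(f')|\le\ell^{-1/2+2\kappa}\max_W|f-f'|$.
\item[(c)] $G_1(\check f)=-G_1(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
First, $F_i(g)-F_i(g')=O(\ell^{-1/10})$ if $g-g'$ is within $\ell^{1/5}$ of a constant on $4J_\ell$. Indeed, by translation and Lemma \ref{local}(a), we may assume that $|g-g'|\le2\ell^{1/5}$ everywhere. As in \eqref{err}, the heights then differ by $C\ell^{1/5}$ in $L^1$ and by $C(\ell^{1/5}w_\ell)^{1/2}$ in $L^2$. This gives the bound. In particular, the parity of $x+y$ plays no role.

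For an interval $I$, let $\Pi_If$ be the average of
\[
\max_{x'\in I}\{f(x')-\tfrac12\ell^{-\tau}|\cdot-x'|^\alpha\}\quad\text{and}\quad\min_{x'\in I}\{f(x')+\tfrac12\ell^{-\tau}|\cdot-x'|^\alpha\}\;.
\]
The map $\Pi_I$ takes values in $\frac12\mc R_\ell$, leaves such functions unchanged on $I$, and is a contraction for the supremum norm. For symmetric $I$ it commutes with $f\mapsto\check f$. Define
\[
G_i(f)=\E F_i(\Pi_{4J_\ell}h^{\tilde f}_\ell),\qquad\tilde f=\Pi_W(f-f(0))\;.
\]
Lemma \ref{local}(c) gives (b).

The same lemma shows that the solutions started from $g_n\pm k$ coalesce over $x+4J_\ell$ with probability at least $1-\ell^{-1/3}$. They then agree there with $\sigma^g$ and, by Lemma \ref{local}(a), with the solution used in $G_i$. With the first paragraph, this gives (a).

The symmetry $\Theta$ maps $[g]$ to a configuration between $[\check g-2]$ and $[\check g]$. It exchanges the top and the bottom of the interface, which by $\mf S_\ell$ differ by at most $3\ell^{1/10}$. Hence $F_1(\check g)=-F_1(g)+O(\ell^{-1/10})$. With Lemma \ref{local}(c) and the first paragraph, this gives (c).
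\end{proof}

Let $Z_t=\sqrt\chi\int_0^tP_{t-s}\,dB_s$, where $B(x)$, $x\in\Z$, are independent Brownian motions.

\begin{lemma}\label{gauss}
With step $\ell$, for $t=n\ell^2\le L^2$ and $x\in J_L$,
\[
\big|\E G_i(g_n(x+\cdot))-\E G_i((P_tg+Z_t)(x+\cdot))\big|\le K^{-3}\;.
\]
\end{lemma}

\begin{proof}
Let $b=\ell^{1-30\kappa}$ and $s=\ell^{1/2-30\kappa}$. Take a grid of mesh $b$ in $x+W$. It has $m\le\ell^{31\kappa}$ points. To each of the two fields associate the vector $Y\in\R^m$ of the values on the grid of its image under $P_{b^2}$. Up to a negligible event, the field is within $Cb^\alpha$ of the step function built from $Y$.

Evaluate $G_i$ at this step function, and convolve in $Y$ with a Gaussian of covariance $s^2I$. By Lemma \ref{G}(b), the two operations cost at most
\[
C\ell^{-1/2+2\kappa}(b^\alpha+s\sqrt m)+C\ell^{-1/10}\le\ell^{-12\kappa}\;.
\]
The resulting function of $Y$ has derivatives of order $j\le3$ bounded by $Cs^{-j}$.

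Now expand the tame profile at time $t$ by \eqref{dec}, with the smaller step $\ell_*$. By \eqref{err2}, dropping the terms $e_j$ costs $Cs^{-1}m(L/\ell_*)^2\ell^{1/2-\delta/4}$. Replace the martingale increments of $Y$ by the corresponding Gaussian increments one at a time, starting from the last, as in Lindeberg's method.

The first-order terms vanish. By \eqref{cov}, each entry of the conditional covariances differs from the Gaussian one, in total over all steps, by at most
\[
C\big(L\ell_*^{-\delta/3}+\ell_*^{1+3\gamma}\log L+\ell_*^2/b\big)\le\ell^{1-999\kappa}\;.
\]
The last term is the error of a Riemann sum. The second-order terms thus cost $Cm^2s^{-2}\ell^{1-999\kappa}$. By \eqref{var}, the third-order terms cost $Cs^{-3}m^{3/2}w_{\ell_*}L$. These three costs are below $\ell^{-100\kappa}$, and $K^3\le\ell^{9\kappa}$.
\end{proof}

\subsection{Proof of $\mf M_L$}

Let $t=n\ell^2$ with $n\ge K^{1/4}$. For a vector $u$ of increments on $W$, let $\Psi^i_t(u)=\E G_i(u+\nabla Z_t)$. The covariance of $\nabla Z_t$ is $(\chi/2D)(I-P_{2t})$, and the trace of $P_{2t}$ on $W$ is at most $C\ell^\gamma n^{-1/2}\le1/4$.

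Hence $\nabla Z_t$ contains on $W$ an independent white noise of variance $\chi/4D$. So the first two derivatives of $\Psi^i_t$, in the Euclidean norm, are bounded by $C$. Adding an independent field of covariance $(\chi/2D)P_{2t}$ turns $\Psi_t^i$ into $\Psi_\infty^i$. Therefore
\begin{equation}\label{psi}
|\Psi^i_t-\Psi^i_\infty|+\|\nabla\Psi^i_t-\nabla\Psi^i_\infty\|\le C\ell^\gamma n^{-1/4}\;.
\end{equation}

Let $\phi=P_tg$. Split the increments of $\phi(x+\cdot)$ on $W$ as $u_1+u_2+u_3$, where $u_1$ is constant, $u_2=\Delta\phi(x)\,\iota$ with $\iota(x')=x'+1/2$, and $u_3$ is the Taylor remainder. Then
\[
\|u_j\|\le L^{(j+1)\gamma}\,n^{1/4-j/2},\qquad j=1,2,3\;.
\]
Reversing the order of the increments preserves the law of $u_1+\nabla Z_t$. By Lemma \ref{G}(c),
\[
\Psi^1_t(u_1)=O(\ell^{-1/10})\;.
\]
This is the cancellation of the velocity at every slope. Let $c_*=\langle\nabla\Psi^1_\infty(0),\iota\rangle$, so that $|c_*|\le\ell^{3/2+2\gamma}$. Expanding around $u_1$, and using \eqref{psi} and the two lemmas, we get
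\begin{align}
\E F_1(g_{n+1}(x+\cdot))&=c_*\Delta P_tg(x)+O(L^{7\gamma}/n)\;,\label{F1}\\
\E F_2(g_{n+1}(x+\cdot))&=\Psi^2_\infty(0)+O(L^{7\gamma}n^{-1/4})\;.\label{F2}
\end{align}
Define
\[
D_L=D+\ell^{-3/2-\delta}c_*\;,\qquad\chi_L=\chi+\ell^{-\delta/2}\Psi^2_\infty(0)\;.
\]
These constants do not depend on $g$. They satisfy the bound announced in Section \ref{s3}.

Let $T=L^2$. The height $h^g_L$ is within $2L^{1/10}$ of $g_{K^2}$. Take expectations in \eqref{dec} with step $\ell$, and use \eqref{err}. Use $|F_1|\le1$ for the first $K^{1/4}+1$ steps and \eqref{F1} for the others. Since $\Delta$ commutes with $P_t$,
\[
\E h^g_L(0)=P_Tg(0)+(D_L-D)\,T\Delta P_Tg(0)+O\big(\ell^{1/2-\delta}K^{1/4}\big)\;.
\]
The first two terms equal $e^{TD_L\Delta}g(0)+O(\ell^{-2\delta+4\gamma}L^\alpha)$. Both errors are $o(L^{1/2-\delta})$. This proves the first half of $\mf M_L$.

By \eqref{err2} and \eqref{var}, the terms $e_j$ contribute to $V_L(g)$ at most
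\[
CL^{1+\gamma}\cdot\sqrt L\cdot K^2\ell^{1/2-\delta}=o(L^{2-\delta/2})\;.
\]
For the martingale part, use \eqref{cov} with $\phi=p_{t'}$ and $\psi=P_{t'}\mathbf 1_{2J_L}$, where $t'=T-(n+1)\ell^2$. Up to negligible terms, $\psi=1$ wherever $\phi$ is not negligible, so the error in \eqref{cov} disappears. By \eqref{F2}, this part contributes
\[
\sum_{n<K^2}\sum_xp_{T-(n+1)\ell^2}(x)\,\E V_n(x)=\chi_LL^2+O\big(\ell^{2-\delta/2}L^{7\gamma}K^{3/2}\big)\;.
\]
The error is $o(L^{2-\delta/2})$, and $\mf M_L$ follows.

\section{Conditions $\mf C$ and $\mf Z$: coalescence}\label{s9}

\subsection{Proof of $\mf C_L$}

Let $[g]\le[g']$ differ at one site, which we may take over $0$. By $\mf C_\ell$, the solutions still differ at time $\ell^2$ with probability at most $\ell^{-3/2+\kappa}$. Since $K^\kappa\ge L^{100\gamma}$, it is enough to show that they then survive until time $L^2$ with conditional probability at most $K^{-3/2}L^{20\gamma}$.

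Decompose both solutions with step $\ell_*$, counting the steps from time $\ell^2$. Let
\[
u_n=g'_n-g_n,\qquad m_n=\sum_{x\in3J_L}u_n(x),\qquad m_*=\ell^{3/2-\kappa}K^{-2}\;.
\]
We have $u_n\ge-CL^{1/10}$. By Lemma \ref{local}(a) at scale $L$, $|u_n|\le CL^{1/10}$ outside $2J_L$. The same lemma and $\mf T$, at scales $\ell$ and $L$, give $m_0\le\ell^{3/2+2\gamma}$ and $m_n\le L^{3/2+2\gamma}$.

Consider the martingale $M_n=m_0+\sum_{j\le n}\sum_{x\in3J_L}(\zeta_j'-\zeta_j)(x)$. Its increments are $o(m_*)$. By \eqref{err2} and Markov's inequality, $|M_n-m_n|\le m_*/2$ for all $n$, except with conditional probability $K^{-2}$. Let $n_*$ be the first step at which $m_n\le m_*$, or one of the bounds above fails.

We bound the variance of an increment from below for $n<n_*$. Let
\[
U=\{x\in3J_L:u_n(x)\ge m_n/(20L^{1+\gamma})\},\qquad\bar u=\max_{3J_L}u_n\;.
\]
The set $U$ carries at least half of the mass, so $|U|\ge m_n/(2\bar u)$. Since $u_n\in\mc H(1)$, also $|U|\ge c\bar u^{1/\alpha}$. Hence $|U|\ge cm_n^{1/(1+\alpha)}$.

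Let $X=\sum_{x\in U}\zeta'_{n+1}(x)$. On $U$ we have $u_n\ge\ell_*^{1/2+3\gamma}$, so by Lemma \ref{local}(b) $X$ is essentially uncorrelated with $\zeta_{n+1}$. Thus
\[
\E_n[X(M_{n+1}-M_n)]\ge c\,\ell_*^2|U|,\qquad\E_nX^2\le C\ell_*^{2+2\gamma}|U|\;.
\]
By the Cauchy--Schwarz inequality, $\E_n(M_{n+1}-M_n)^2\ge\ell_*^2L^{-4\gamma}M_n^{2/3}$. Hence $M_n^{4/3}-n\ell_*^2L^{-5\gamma}$, stopped at $n_*$, is a submartingale. Optional stopping gives $\E M_{n\wedge n_*}^{4/3}\le Cm_0L^{1/2+\gamma}$. Therefore
\[
\P[n_*\ell_*^2>L^2/2]\le K^{-3/2}L^{10\gamma}\;.
\]

If $m_{n_*}\le m_*$, apply Lemmas \ref{restart}(a) and \ref{local}(c) at scale $\ell$. The solutions coalesce over $2J_L$ within time $\ell^2$, except with probability $CK^{-2}$. Elsewhere they already agree. This proves $\mf C_L$.

\subsection{Proof of $\mf Z_L$}

Assume premise (i), and let $\ell'=L^{4/5}$ and $t_0=r_L+\ell'^2$. By Lemma \ref{restart}(a), $\sigma$ lies between the solutions $\sigma^\pm$ started at time $r_L$ from $g\pm(\omega_L+L^{1/3})$.

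By Lemma \ref{local}(c), at time $t_0$ they agree over any given interval of length $\ell'$ in $[-L/2,L/2]$ with probability at least $1/2$. By Lemma \ref{local}(a), we may treat $L^{1/10}$ well separated intervals as independent. So, except with probability $L^{1-2Q}$, $\sigma=\sigma^+$ over some such interval $I'$.

Apply Proposition \ref{wall} to $\sigma^+$ as in the proof of $\mf S_L$, with $a=\lambda^{1/5}$ and $\beta=\lambda^{-\gamma/3}$. At time $t_0$ it provides a set $Y'$ and a profile which is, up to an error $1$, of the form $g'=P_{t_0}g+f'$ with $f'\in\mc H(2\eta)$. Let $I$ be the middle half of $I'$, and $Y=Y'\cap I$.

Then $\sigma$ is within $\lambda^{1/4}+\lambda^{-\gamma/5}d_Y^\alpha$ of $g'$. Over $I'$ this holds because $\sigma=\sigma^+$. Elsewhere $d_Y\ge\ell'/5$, and by Lemma \ref{restart}(b) the deviation is at most $Cw_{\ell'}+CL^{-\gamma/10}(|x|-L/2)_+^\alpha$.

Now apply Proposition \ref{wall} to $\sigma$ itself. At all times $t\in[L^2/2,L^2]$ with $t-t_0\in\lambda^2\Z$, the solution is within
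\[
\lambda^3+(|x|-4K_0L)_+^\alpha\quad\text{of}\quad P_tg+f_t,\qquad f_t\in\mc H(3\eta)\;.
\]
It remains to improve the constant $3\eta$. Let $F$ be the top at time $L^2$ minus $P_{L^2}g$, on $[-2K_0L,2K_0L]$. The thickness there is $O(\lambda^3)$. We claim that, for $s=|x-x'|$,
\[
|F(x)-F(x')|\le\tfrac12L^{-\gamma/100}s^\alpha+C\lambda^3\;.
\]
This is clear for $s\le L^{1/10}$. For larger $s$, let $T\approx(L^{\gamma/40}s)^2$. If $\sqrt T\le L^{1-\gamma/100}$, apply Lemma \ref{restart}(b) from time $L^2-T$. It bounds the difference by
\[
CsT^{(\alpha-1)/2}+Cw(T)+C\lambda^3\le CL^{-\gamma/81}s^\alpha+C\lambda^3\;.
\]
Otherwise $s\ge L^{1-\gamma/25}$, and the same lemma, from time $r_L$, gives $|F|\le CL^{\alpha-\gamma/10}\le L^{-\gamma/20}s^\alpha$. This proves the claim.

Replacing $D$ by $D_L$ adds a function in $\mc H(L^{-\delta/4})$. As $\lambda^3=o(L^{1/10})$, conclusion (ii) follows. This completes the inductive step.

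\section{The conditions for the zero-temperature dynamics}\label{s10}

Let $\epsilon=0$ and let $\ell$ be large. We write w.o.p.\ when the probability of failure is smaller than any power of $\ell$, uniformly in the data. Let $n=\lceil\log^5\ell\rceil$.

In a background, each spin agrees with at least $d+2$ of its neighbors. If $b^-\le\sigma\le b^+$, the same is true outside layer $0$. Such spins never flip. In layer $0$ the neighbors from other layers cancel. We may therefore assume that $d=2$.

\subsection{Staircases}

A \emph{staircase} is a path $H$ with steps $\pm1$ and $x+H(x)$ odd. We identify it with the configuration which is $+1$ exactly where $y<H(x)$. Each $[g]$, $g\in2\mc R_\ell$, is a staircase. A staircase evolves by flipping each corner at rate $1/2$, so its steps $\eta_t$ perform the symmetric exclusion process.

With $D=1/2$ we have $H_t=P_tH_0+N_t$, where $N$ is the convolution of $p$ with orthogonal martingales of bounded jumps and rates. By Freedman's inequality, w.o.p.\ in any region of polynomial size,
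\begin{equation}\label{noise}
|N_t(x)|\le(1+t)^{1/4}\log^2\ell,\qquad|N_t(x)-N_t(x')|\le|x-x'|^{1/2}\log^2\ell\;.
\end{equation}
This gives $\mf T_\ell$, $\mf S_\ell$ and the first half of $\mf M_\ell$.

The quadratic variation at $x$ has rate $1-\eta_t(x-1)\eta_t(x)$. Hence
\[
\sum_x\Cov(H_T(0),H_T(x))=\int_0^T\sum_xp_{T-t}(x)\,\E[1-\eta_t(x-1)\eta_t(x)]\,dt\;.
\]
The covariance of two distinct steps solves the backward equation of two exclusion particles, with source $-\frac12(\nabla\E\eta_t)^2=O(1/(1+t))$ on adjacent pairs. Two particles are adjacent at time $t$ with probability $O((1+t)^{-1/2})$. So this covariance is $O(t^{-1/2}\log t)$. Also $|\E\eta_t|\le Ct^{(\alpha-1)/2}$. The integral is therefore $T+O(T^{3/5})$, and $\mf M_\ell$ holds with $\chi_\ell=1$.

Let two staircases use the same marks over an interval. Comparison with $H\vee H'$ and $H\wedge H'$ shows that $\E|H_t-H'_t|$ is a subsolution of the heat equation there. As $H-H'$ is integer valued, we obtain the following fact.
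\begin{equation}\label{lin}
\text{Up to time $\ell^2$, discrepancies w.o.p.\ move by less than $\ell^{1+\gamma/2}$.}
\end{equation}

For $\mf C_\ell$, the number $m_t$ of sites between $H\le H'$ is a martingale with $m_0=1$. By \eqref{noise} and \eqref{lin}, w.o.p.\ $m_t\le\ell^{3/2+2\gamma}$, the set $\{H<H'\}$ has at least $m_t^{2/3}/n$ points, and every interval of length $n$ contains a corner of $H$. Each component of $\{H<H'\}$ also contains a corner of $H$. Each corner in this set changes $m_t$ at rate at least $1/2$.

So $m_t$ jumps at rate at least $\ell^{-\gamma}m_t^{2/3}$. As in Section \ref{s9}, optional stopping for $m_t^{4/3}$ gives $\P[m_{\ell^2}>0]\le\ell^{-3/2+3\gamma}$. This proves $\mf C_\ell$. These arguments apply to all large real $\ell$, and so do Lemma \ref{local}(a) and (c).

\subsection{Loss of area}

For a configuration lying between two staircases, let $\overline H$ be the lowest staircase above it and $\underline H$ the highest one below it. These envelopes never enclose an isolated single site.

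By monotonicity, after an update the new envelopes lie between the updated old ones. Record the two differences as nonnegative measures $\overline\nu,\underline\nu$ on space-time, and call $\nu=\overline\nu+\underline\nu$ the \emph{loss}. Then
\begin{equation}\label{loss}
\overline H_t=P_t\overline H_0+\overline N_t-\int_0^tP_{t-s}\,\overline\nu(ds),\qquad\underline H_t=P_t\underline H_0+\underline N_t+\int_0^tP_{t-s}\,\underline\nu(ds)\;,
\end{equation}
where $\overline N$ and $\underline N$ satisfy \eqref{noise}.

\begin{lemma}\label{edge}
Suppose that the envelopes agree on $[X-n^4,X]$ and differ at $X+1$. Suppose also that the run of equal steps which ends at $X$ has length $k\le n$. With probability at least $c$, a loss occurs within time $Cn^2$ and within distance $n^3$ of $X$.
\end{lemma}

\begin{proof}
Let $h=\overline H(X)$. The first site between the envelopes is $v=(X+1,h)$. Call the position \emph{exposed} if the last common step goes down and $\sigma(v)=-1$, or if it goes up and $\sigma(v)=+1$.

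In the first case, the site $(X,h+1)$ is a corner of $\overline H$ but has three negative neighbors in $\sigma$. An update there with a positive coin causes a loss. The second case is symmetric. So an exposed position produces a loss within unit time with probability at least $c$.

Otherwise assume, by symmetry, that the last step goes down and $\sigma(v)=+1$. As long as there is no loss, $X$ and $k$ change only as follows.
\begin{itemize}
\item The corner of $\overline H$ at $X$, or the common corner at $X-k$, flips. Each has rate $1/2$. Then $k$ decreases by one or, if $k=1$, the position becomes exposed.
\item The site $v$ leaves $\overline H$, or a common corner at $X-k-1$ flips. Each has rate at most $1/2$. Then $k$ increases by one.
\item The site $v$ joins $\underline H$. Then $k$ becomes $1$.
\end{itemize}
In each case $X$ moves by at most one, since the envelopes never enclose a single site. Thus $k$ is dominated by a symmetric random walk, and the position becomes exposed within time $Cn^2$ with probability at least $1/2$. In this time the other end of the common interval has no influence, except with probability $o(1)$.
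\end{proof}

\subsection{Proof of $\mf Z_\ell$ and $\mf L_\ell$}

Assume premise (i) of $\mf Z_\ell$, and count time from $r_\ell$. We may replace the configuration by $[g]$ outside $\Lambda_\ell$. Let $R=4\ell^{1+\gamma}$. Evaluate $\overline H-\underline H\ge0$ at time $2\ell^2$ by \eqref{loss}. W.o.p., for all $x$,
\[
\nu([x-\ell,x+\ell]\times[0,\ell^2])\le C\ell\,(\ell+|x|)^\alpha\;.
\]
In particular, the loss over $[-R,R]$ until time $\ell^2$ is at most $\ell^{3/2+3\gamma}$.

Call an integer $t\in[\ell^{1.9},2\ell^{1.9}]$ \emph{calm} if $\nu([-R,R]\times[t-s,t])\le s\ell^{-1/10}$ for all $s\ge1$. By the Hardy--Littlewood maximal inequality, all but $\ell^{1.7}$ of these integers are calm.

At a calm time, on $[-3R/4,3R/4]$, the integrals in \eqref{loss} have gradient $O(\ell^{-1/10}\log\ell)$, and $\nabla P_t\overline H_0=o(1)$. By \eqref{noise}, $\overline H$ has no run of length $n$ there.

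Moreover, the staircases started from $[g\pm\omega_\ell]$ w.o.p.\ agree at time $t$ on some interval of length $\sqrt t$ in $[-\ell,\ell]$. This follows from Lemma \ref{local}(a) and (c) at scale $\sqrt t$, applied to $\ell^{1/25}$ well separated intervals. The envelopes agree on this interval too.

Suppose that at every calm time the envelopes differ somewhere in $[-R/2,R/2]$. Then the hypothesis of Lemma \ref{edge}, or its mirror image, holds at every calm time. By the strong Markov property the loss would w.o.p.\ exceed $\ell^{1.8}$, which is impossible. So w.o.p.\ the envelopes agree on $[-R/2,R/2]$ at some stopping time $t_*\le2\ell^{1.9}$.

From then on, $\sigma$ lies between the staircases started from these envelopes. By \eqref{lin} they agree over $J_\ell$ until time $\ell^2$. At that time $\sigma$ is thus, over $J_\ell$, exactly a staircase of the form
\[
P_{\ell^2}g+P_{\ell^2-t_*}(\overline H_{t_*}-P_{t_*}g)+N\;.
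\]
The shift of time by $r_\ell$ changes this by $o(1)$. On $[-2K_0\ell,2K_0\ell]$ the second term has gradient $O(\ell^{\alpha-1-\gamma/10})$. With \eqref{noise}, this gives conclusion (ii), and $\mf Z_\ell$ holds.

For $\mf L_\ell$, let both solutions be tame at time $r_\ell$. Apply the preceding argument at scale $\ell^{1/3}$ around every point of $2J_\ell$. At time $r_\ell+\ell^{2/3}$ both are w.o.p.\ exact staircases over $2J_\ell$, and until then discrepancies have moved by less than $\ell$. Their four envelopes therefore agree over $\frac12J_\ell$. Apply \eqref{lin} to the staircases started from these envelopes. This proves $\mf L_\ell$ and completes the proof of Theorem \ref{t3}.

\end{document}
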